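\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Fsp}{\mathcal F_{s,p}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Fractional boundary Harnack inequalities: a short proof]
{A short proof of the boundary Harnack inequality for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Nystr\"om's boundary Harnack inequality for the
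fractional $p$-Laplacian in Reifenberg flat domains, including the H\"older
continuity of quotients up to the boundary. The proof covers all $0<s<1$ and
$p\ge2$, and every open set with interior and exterior corkscrews. It rests on
one growth lemma for the quotient $u/v$, obtained by a De Giorgi iteration for
the functions $(tv-u)_+$. The iteration uses no Sobolev or Poincar\'e inequality
for the linearized kernel. As a result, gradient estimates, half-space
approximation, and deformations of solutions are not needed. The only regularity
theory we quote is the interior theory of Di Castro, Kuusi, and Palatucci.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

For the $p$-Laplace equation, boundary Harnack inequalities and H\"older
estimates for ratios of positive solutions in Lipschitz and Reifenberg flat
domains go back to Lewis and Nystr\"om \cite{LN07,LN10} and to Lewis,
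Lundstr\"om, and Nystr\"om \cite{LLN}. Their method is to show that gradients do
not degenerate near the boundary, and then to apply weighted linear theory to the
linearized equation. Nystr\"om \cite{N} recently carried this program over to the
fractional $p$-Laplacian. In that setting the linearized kernel vanishes, for
$p>2$, wherever the solution takes equal values at two points. Much of \cite{N}
is spent on recovering coercivity in spite of this degeneracy.

Our purpose is to prove the theorem of \cite{N} by a direct argument in which the
degeneracy does no harm. Throughout the paper $n\ge2$, $0<s<1$, and
$2\le p<\infty$. With $J(a)=|a|^{p-2}a$, the operator and its tail are
\begin{gather*}
 \Fsp u(x)=\operatorname{PV}\int_{\R^n}\frac{J(u(x)-u(y))}{|x-y|^{n+sp}}\dd y,\\
 \Tail(f,z,r)=\biggl(r^{sp}\int_{\R^n\setminus B_r(z)}
 \frac{|f(y)|^{p-1}}{|y-z|^{n+sp}}\dd y\biggr)^{1/(p-1)}.
\end{gather*}
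For an open set $\Om$ we put $D_r(z)=\Om\cap B_r(z)$. The corkscrew condition and
the notion of solution are defined in Section~\ref{sec:geometry}.

\begin{thm}\label{thm:main}
Let $0<s<1$, $2\le p<\infty$, and $L\ge2$. There are $C\ge1$ and
$\alpha\in(0,1)$, depending only on $n,s,p,L$, such that the following holds.
Let $\Om$ satisfy the $(L,r_0)$-corkscrew condition, and let $w\in\partial\Om$
and $0<r\le r_0$. Let $u,v\in L^{p-1}_{\mathrm{loc}}(\R^n)$ be nonnegative in
$\R^n$, with finite tails, and not almost everywhere zero. Assume that
\[
 \Fsp u=\Fsp v=0\quad\text{in }D_{4r}(w),\qquad
 u=v=0\quad\text{on }B_{4r}(w)\setminus\Om,
\]
in the sense of Definition~\ref{def:solution}. Then, for all $A,x,y\in D_r(w)$,
\begin{gather}
 C^{-1}\frac{u(A)}{v(A)}\le\frac{u(x)}{v(x)}\le C\frac{u(A)}{v(A)},
 \label{eq:bhi}\\
 \biggl|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\biggr|
 \le C\biggl(\frac{|x-y|}{r}\biggr)^\alpha.\label{eq:holder}
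\end{gather}
\end{thm}

\begin{rem}
A $(\delta,r_0)$-Reifenberg flat set with $\delta<1/8$ satisfies the
$(4,r_0)$-corkscrew condition; see Remark~\ref{rem:reifenberg}. Hence
Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{N}, for the same class of
solutions and with constants depending only on $n,s,p$. It also removes the
restriction $p<2/(1-s)$ made there, and it covers Lipschitz and NTA domains,
which were left open in \cite[Section~9]{N}.
\end{rem}

\subsection{Relation to the literature}

In the linear case, boundary comparison was proved by Bogdan \cite{Bog} in
Lipschitz domains and was later extended to arbitrary open sets and general jump
processes; see \cite{BKK08,BKK15}. The linear argument closest to ours is that of
Ros-Oton and Serra \cite{RS}, and we borrow three things from it. Solutions are
normalized by a weighted integral over $\R^n$. An interior ball acts, through the
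non-local term, as a source near the boundary. H\"older continuity comes from
applying one estimate to $u-mv$ and to $Mv-u$, keeping track of the tails. In
\cite{RS} the problem is localized by adding a smooth function to a solution.
That step relies on linearity, and Lemma~\ref{lem:growth} takes its place here.
The use of the interaction between $f_+$ and $f_-$ in non-local energy estimates
is familiar from Caffarelli, Chan, and Vasseur \cite{CCV} and Cozzi \cite{Coz}.

For $p>2$, the only earlier proof of \eqref{eq:bhi} and \eqref{eq:holder} that we
know of is the one in \cite{N}. It combines half-space estimates, a compactness
argument, the $C^{1,\alpha}$ theorem of Giovagnoli, Jesus, and Silvestre
\cite{GJS}, a Harnack theory for weighted non-local forms, and deformations of
solutions. We use none of these, and we quote no result from \cite{N}. We do
follow its formulation of the problem. Proposition~\ref{prop:basic} and the
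geometric decay \eqref{eq:decay} have counterparts there, and we prove them below.

Hara \cite{Hara} has recently proved the boundary Harnack inequality for the
local $p$-Laplacian in uniform domains. He iterates on the level sets of the
quotient, and he tests at two levels in order to control the gradients of both
solutions. Step~2 in the proof of Lemma~\ref{lem:growth} is a non-local form of
this device. His iteration is closed by a Sobolev inequality and gives two-sided
bounds. For \eqref{eq:holder} we need an estimate that stays uniform as the
levels merge, and we close the iteration in a different way. We also mention the
strong comparison principle of Li and Wang \cite{LW} for fractional $p$-harmonic
functions, of which Proposition~\ref{prop:weak} is a quantitative relative at the
boundary.

\subsection{Convention on constants}

Unless we say otherwise, $c$ and $C$ are positive constants depending only on
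$n,s,p,L$. We write $X\asymp Y$ for $cY\le X\le CY$, and $B_r=B_r(0)$. Suprema and
infima are essential ones, and powers with exponent $p-2=0$ are read as $1$.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

Both conclusions follow from a weak Harnack inequality for $u-mv$,
Proposition~\ref{prop:weak}. Roughly, if $u\ge mv$ in a boundary ball, and
$u-mv$ has mean $I$ on a corkscrew ball, then $u\ge(m+cI)v$ in a smaller boundary
ball, up to a tail. The case $m=0$ gives \eqref{eq:bhi}, and iteration gives
\eqref{eq:holder}.

To prove this inequality, let $\eps$ be a small multiple of $I$ and let
$m+\eps\le t\le m+2\eps$. By homogeneity $tv$ is a solution, so $f=tv-u$ solves a
linear equation with a nonnegative symmetric kernel $K$. Testing with
$\eta^2f_+$ gives, schematically,
\begin{multline*}
 \iint|\eta f_+(x)-\eta f_+(y)|^2K+I\int\eta^2f_+\\
 \le C\iint f_+(x)f_+(y)\,|\eta(x)-\eta(y)|^2K .
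\end{multline*}
The second term is the contribution of the corkscrew ball, and it controls the
size of the set $\{f>0\}$. The first term, used for two values of $t$, controls
the $p$-energies of $u$ and $v$ on that set. The main point is that the right
side involves only pairs with \emph{both} points in $\{f>0\}$. H\"older's
inequality and an elementary bound for a Riesz potential then make it superlinear
in the two controlled quantities. This gain replaces the Sobolev inequality.
Since all three terms are of order $\eps^2$, the iteration is uniform in $\eps$.

\subsection{Organization of the paper}

Section~\ref{sec:geometry} contains the definitions, and Section~\ref{sec:basic}
contains standard estimates for a single solution. The growth lemma is proved in
Section~\ref{sec:linear} and Theorem~\ref{thm:main} in
Section~\ref{sec:comparison}. Section~\ref{sec:concluding} comments on the scope
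of the argument.

\section{Geometry and the weak formulation}\label{sec:geometry}

We fix here the geometric hypothesis and the class of solutions, and we check
that the test functions used later are admissible.

\subsection{Domains}

\begin{defn}
An open set $\Om\subsetneq\R^n$ satisfies the \emph{$(L,r_0)$-corkscrew
condition} if, for all $z\in\partial\Om$ and $0<r\le r_0$, each of the sets
$D_r(z)$ and $B_r(z)\setminus\Om$ contains a ball of radius $r/L$. We fix such a
ball in $D_r(z)$ and denote by $B^*_r(z)$ the concentric ball of radius $r/(4L)$.
\end{defn}

\begin{rem}\label{rem:reifenberg}
The set $\Om$ is $(\delta,r_0)$-Reifenberg flat if, for all $z\in\partial\Om$ and
$0<r\le r_0$, there are orthonormal coordinates centered at $z$ in which
\[
 B_r\cap\{x_n>\delta r\}\subset\Om\cap B_r\subset B_r\cap\{x_n>-\delta r\}.
\]
If $\delta<1/8$, the balls $B_{r/4}(\pm re_n/2)$ give the corkscrew condition
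with $L=4$.
\end{rem}

\subsection{Energy spaces and weak conditions}

We write
\[
 \Delta f=f(x)-f(y),\qquad \mathrm d\nu=\frac{\mathrm dx\dd y}{|x-y|^{n+sp}},\qquad
 [f]_G^p=\iint_{G\times G}|\Delta f|^p\dd\nu .
\]
The space $W^{s,p}(G)$ consists of the $f\in L^p(G)$ with $[f]_G<\infty$, and
$W^{s,p}_0(G)$ is the closure of $C_0^\infty(G)$ in $W^{s,p}(\R^n)$. We measure
the size of a function by the norm
\[
 N(f,z,r)=\biggl(r^{sp}\int_{\R^n}
 \frac{|f(y)|^{p-1}}{\max\{r,|y-z|\}^{n+sp}}\dd y\biggr)^{1/(p-1)} .
\]
Thus $N(f,z,r)^{p-1}=r^{-n}\int_{B_r(z)}|f|^{p-1}+\Tail(f,z,r)^{p-1}$. Comparing
the weights, we see that
\begin{equation}\label{eq:N}
 N(f,z',r')\asymp N(f,z,r)\qquad\text{if }r'\asymp r\text{ and }|z-z'|\le Cr.
\end{equation}
The tail space $L^{p-1}_{sp}(\R^n)$ is defined by $N(f,0,1)<\infty$. Put
\[
 \cE(f,\varphi)=\frac12\iint_{\R^{2n}}J(\Delta f)\,\Delta\varphi\dd\nu .
\]
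A function $f\in W^{s,p}_{\mathrm{loc}}(G)\cap L^{p-1}_{sp}(\R^n)$ is a
subsolution in $G$ if $\cE(f,\varphi)\le0$ for all nonnegative
$\varphi\in C_0^\infty(G)$. It is a supersolution if $-f$ is a subsolution, and a
solution if it is both. If $\varphi$ has compact support in a ball $B$, then by
symmetry
\begin{equation}\label{eq:split}
 \cE(f,\varphi)=\frac12\iint_{B\times B}J(\Delta f)\,\Delta\varphi\dd\nu
 +\int_B\varphi(x)\int_{\R^n\setminus B}\frac{J(\Delta f)}{|x-y|^{n+sp}}\dd y\dd x .
\end{equation}

\begin{defn}\label{def:solution}
Let $B$ be a ball. A function $u\in W^{s,p}(B)\cap L^{p-1}_{sp}(\R^n)$ satisfies
$\Fsp u=0$ in $\Om\cap B$ and $u=0$ on $B\setminus\Om$ if it is a solution in
$\Om\cap B$, vanishes almost everywhere on $B\setminus\Om$, and
$\eta u\in W^{s,p}_0(\Om\cap B)$ for every $\eta\in C_0^\infty(B)$. We denote by
$\cS(B)$ the set of such functions that are nonnegative in $\R^n$ and not almost
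everywhere zero.
\end{defn}

This is the definition used in \cite[Section~2]{N}. It is invariant under
multiplication by positive constants, and under translations and dilations
applied to $u$ and $\Om$ together. Multiplying approximating sequences by a
cutoff shows that $\cS(B)\subset\cS(B')$ when $B'\subset B$.

\begin{lem}\label{lem:test}
Let $u,v\in\cS(B)$, $\varphi\in C_0^\infty(B)$, and $t\in\R$. Let $T:\R\to\R$ be
Lipschitz with $T(0)=0$, and put $\psi=\varphi\,T(u-tv)$. Then
$\cE(u,\psi)=\cE(v,\psi)=0$.
\end{lem}

\begin{proof}
Take $\chi\in C_0^\infty(B)$ equal to one near $\supp\varphi$. By
\eqref{eq:split} and H\"older's inequality, $\cE(u,\cdot)$ and $\cE(v,\cdot)$ are
bounded linear functionals on the space of functions in $W^{s,p}(\R^n)$
supported in $\supp\chi$. Let $h_j\in C_0^\infty(\Om\cap B)$ converge to
$\chi(u-tv)$ in $W^{s,p}(\R^n)$. The functions $\varphi\,T(h_j)$ are Lipschitz
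with compact support in $\Om\cap B$, so by mollification both functionals vanish
on them. They are bounded in $W^{s,p}(\R^n)$ and tend to $\psi$ in $L^p$. Hence
they tend to $\psi$ weakly in $W^{s,p}(\R^n)$.
\end{proof}

\section{Basic estimates}\label{sec:basic}

This section concerns one solution at a time, and its arguments are standard. The
outcome is that $N(u,z,r)$ controls $u$ from above on $B_r(z)$ and from below on
the corkscrew ball.

\subsection{Energy and interior estimates}

The following results are due to Di Castro, Kuusi, and Palatucci
\cite[Theorems~1.1, 1.2, 1.4]{DKP16}, \cite[Theorem~1.2]{DKP14}. For the function
class used here, see \cite[Theorems~3--6]{KKP}.

\begin{thm}\label{thm:DKP}
There are $C\ge1$ and $\beta\in(0,1)$, depending only on $n,s,p$, such that the
following holds for $f\in W^{s,p}(B_R)\cap L^{p-1}_{sp}(\R^n)$.
\begin{enumerate}
\item[(i)] If $f$ is a subsolution in $B_R$ and $f\ge0$ in $\R^n$, then
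\begin{gather*}
 \sup_{B_{R/2}}f\le C\Bigl(\fint_{B_R}f^p\Bigr)^{1/p}+C\Tail(f,0,R/2),\\
 [f]_{B_{R/2}}^p\le CR^{-sp}\int_{B_R}\bigl(f^p+\Tail(f,0,R)^{p-1}f\bigr).
\end{gather*}
\item[(ii)] If $f$ is a supersolution in $B_R$ and $f\ge0$ in $B_R$, then, for
$0<\varrho\le R/4$,
\[
 \fint_{B_\varrho}f\le C\inf_{B_\varrho}f+C(\varrho/R)^{sp/(p-1)}\Tail(f_-,0,R).
\]
\item[(iii)] If $f$ is a solution in $B_R$, then it has a representative that is
continuous in $B_R$, and, for $0<\varrho\le R/2$,
\[
 \osc_{B_\varrho}f\le C(\varrho/R)^\beta
 \Bigl(\Bigl(\fint_{B_R}|f|^p\Bigr)^{1/p}+\Tail(f,0,R/2)\Bigr).
\]
\end{enumerate}
\end{thm}

We always use the continuous representative. The next lemma allows us to apply
these interior results at boundary points.

\begin{lem}\label{lem:sub}
Every $u\in\cS(B)$ is a subsolution in the whole ball $B$.
\end{lem}

\begin{proof}
Let $0\le\varphi\in C_0^\infty(B)$ and $\theta_j=\min\{1,ju\}$. If $u(x)>u(y)$,
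then
$\Delta(\varphi\theta_j)=\theta_j(x)\Delta\varphi+\varphi(y)\Delta\theta_j
\ge\theta_j(x)\Delta\varphi$, and $\theta_j(x)\to1$. By Lemma~\ref{lem:test},
symmetry, and dominated convergence,
\[
 0=\cE(u,\varphi\theta_j)\ge\iint_{\{u(x)>u(y)\}}
 J(\Delta u)\,\theta_j(x)\,\Delta\varphi\dd\nu\longrightarrow\cE(u,\varphi).
 \qedhere
\]
\end{proof}

\subsection{Normalization and boundary decay}

\begin{prop}\label{prop:basic}
Let $\Om$ satisfy the $(L,r_0)$-corkscrew condition, let $u\in\cS(B_{4r}(z))$,
and put $N=N(u,z,r)$. There is $\beta=\beta(n,s,p,L)\in(0,1)$ such that the
following holds.
\begin{enumerate}
\item[(a)] $\sup_{B_r(z)}u+r^{s-n/p}[u]_{B_{r/2}(z)}\le CN$.
\item[(b)] If $B_{4r}(z)\subset\Om$, then $u(x)\asymp N$ and
$|u(x)-u(z)|\le CN(|x-z|/r)^\beta$ for $x\in B_r(z)$.
\item[(c)] If $z\in\partial\Om$ and $r\le r_0$, then $u\asymp N$ on $B_r^*(z)$,
and $\sup_{B_{\tau r}(z)}u\le C\tau^\beta N$ for $0<\tau\le1$.
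\end{enumerate}
In particular, $u>0$ in $D_{4r}(z)$.
\end{prop}

\begin{proof}
We may assume that $z=0$, $r=1$, and $N=1$. Put $h(\varrho)=\sup_{B_\varrho}u$.
By Lemma~\ref{lem:sub} and Theorem~\ref{thm:DKP}(i), $h(2)$ is finite.

(a) Let $1\le\sigma<\tau\le2$ and $R=\tau-\sigma$. For $x\in B_\sigma$ we have
$\int_{B_R(x)}u^p\le Ch(\tau)$ and $\Tail(u,x,R/2)^{p-1}\le CR^{-n}$.
Theorem~\ref{thm:DKP}(i) on the balls $B_R(x)$ and Young's inequality give
\[
 h(\sigma)\le CR^{-n/p}h(\tau)^{1/p}+CR^{-n/(p-1)}
 \le\tfrac12h(\tau)+C(\tau-\sigma)^{-n/(p-1)}.
\]
The usual absorption lemma \cite[Lemma~1.1]{GG} yields $h(1)\le C$. The energy
estimate in Theorem~\ref{thm:DKP}(i) now gives
\begin{equation}\label{eq:energy}
 [u]_{B_{1/2}}^p\le CU\le C,\qquad\text{where }U=\int_{B_1}u .
\end{equation}

(b) Fix $0\le\varphi\in C_0^\infty(B_{1/4})$ with $\int\varphi=1$. We use
$\cE(u,\varphi)=0$, the splitting \eqref{eq:split} with $B=B_{1/2}$, and the
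inequality $J(b-a)\ge2^{2-p}b^{p-1}-a^{p-1}$ for $a,b\ge0$. They give
\[
 \Tail(u,0,1/2)^{p-1}\le C[u]_{B_{1/2}}^{p-1}+C\int_{B_{1/4}}u^{p-1}.
\]
By \eqref{eq:N}, \eqref{eq:energy}, and $h(1)\le C$, it follows that
$1\le CN(u,0,1/2)^{p-1}\le CU^{1-1/p}+CU$. Hence $U\ge c$, and
Theorem~\ref{thm:DKP}(ii) with $R=4$ gives $\inf_{B_1}u\ge c$. The upper bound is
(a), and the H\"older estimate follows from (a) and Theorem~\ref{thm:DKP}(iii).

(c) By (b) and \eqref{eq:N}, $u\asymp N(u,0,R)$ on $B^*_R(0)$ for every
$0<R\le1$. In particular, $\Tail(u,0,R)\le Ch(R)$. The function $f=h(R)-u$ is a
supersolution in $B_R$, it is nonnegative there, and $f_-\le u$. For
$\theta\le1/4$, it equals $h(R)$ on an exterior corkscrew ball in
$B_{\theta R}$. Theorem~\ref{thm:DKP}(ii) therefore gives
\[
 L^{-n}h(R)\le C\bigl(h(R)-h(\theta R)\bigr)+C\theta^{sp/(p-1)}h(R).
\]
For a fixed small $\theta$ we obtain $h(\theta R)\le(1-c)h(R)$. Iterating this
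and using (a) proves the decay estimate, after decreasing $\beta$.
\end{proof}

\section{Linearized equations and a growth lemma}\label{sec:linear}

This section contains the main step. Here $\Om$ is an arbitrary open set, and
nothing from Section~\ref{sec:basic} is used.

\subsection{The energy inequality for differences}

For $a,b\in\R$ we have
\[
 J(b)-J(a)=(b-a)\,(p-1)\int_0^1|a+\tau(b-a)|^{p-2}\dd\tau .
\]
The integral is continuous in $(a,b)$, homogeneous of degree $p-2$, and positive
away from the origin. Consequently, for functions $u,v$ and $t>0$,
\begin{equation}\label{eq:kappa}
 J(t\Delta v)-J(\Delta u)=\kappa_t\,\Delta(tv-u),\qquad
 \kappa_t\asymp(|\Delta u|+t|\Delta v|)^{p-2},
\end{equation}
where $\kappa_t=\kappa_t(x,y)$ is symmetric. For $|x|<R$ we denote the exterior
interaction by
\[
 G_t(x,R)=\int_{\R^n\setminus B_R}
 \frac{\kappa_t\,\Delta(tv-u)}{|x-y|^{n+sp}}\dd y .
\]
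By \eqref{eq:kappa}, the integral converges absolutely for almost every such $x$
when $u$ and $v$ have finite tails.

\begin{lem}\label{lem:caccioppoli}
Let $u,v\in\cS(B_R)$, $t>0$, $f=tv-u$, and $\eta\in C_0^\infty(B_R)$. Then
\begin{multline*}
 \iint_{B_R\times B_R}\kappa_t|\Delta(\eta f_+)|^2\dd\nu
 +2\int_{B_R}\eta^2f_+\,G_t(x,R)\dd x\\
 \le\iint_{B_R\times B_R}\kappa_t\,f_+(x)f_+(y)\,|\Delta\eta|^2\dd\nu .
\end{multline*}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:test} and homogeneity,
$\cE(tv,\eta^2f_+)-\cE(u,\eta^2f_+)=0$. Rewrite this by means of
\eqref{eq:split} and \eqref{eq:kappa}. Since
$\Delta f_-\,\Delta(\eta^2f_+)\le0$, we have
\[
 \Delta f\,\Delta(\eta^2f_+)\ge\Delta f_+\,\Delta(\eta^2f_+)
 =|\Delta(\eta f_+)|^2-f_+(x)f_+(y)|\Delta\eta|^2,
\]
and the claim follows. The double integrals are finite by H\"older's inequality.
\end{proof}

\subsection{A growth lemma for quotients}

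The essential feature of the next lemma is that $H$ does not depend on $\eps$.

\begin{lem}\label{lem:growth}
Given $\Lambda\ge1$ and $0<\rho\le1$, there is $H=H(n,s,p,\Lambda,\rho)\ge1$ with
the following property. Put $B=B_{5\rho}$, and let $u,v\in\cS(B)$ satisfy
\[
 u,v\le\Lambda\quad\text{in }B,\qquad [u]_B,[v]_B\le\Lambda .
\]
Let $m\ge0$ and $\eps>0$ satisfy $m+2\eps\le\Lambda$, and assume that $u\ge mv$
in $B$. Assume also that, for each $t\in[m+\eps,m+2\eps]$,
\begin{equation}\label{eq:source}
 G_t(x,5\rho)\ge H\eps\qquad
 \text{for almost every }x\in B_{4\rho}\text{ with }u(x)<tv(x).
\end{equation}
Then $u\ge(m+\eps)v$ almost everywhere in $B_\rho$.
\end{lem}

\begin{proof}
In this proof constants depend on $n,s,p,\Lambda,\rho$, but not on $H$, $m$,
$\eps$, or the index $k$. For $k\ge0$ put
\begin{gather*}
 \rho_k=(1+4\cdot2^{-k})\rho,\qquad t_k=m+(1+2^{-k})\eps,\\
 f_k=t_kv-u,\qquad S_k=B_{\rho_k}\cap\{f_k>0\},\qquad
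 g=|\Delta u|+t_0|\Delta v| .
\end{gather*}
Since $t_0/2\le t_k\le t_0\le\Lambda$, we have $\kappa_{t_k}\asymp g^{p-2}$, and
$\kappa_{t_k}\le C$ on $B\times B$. Moreover,
\begin{equation}\label{eq:levels}
 (f_k)_+\le2\eps v\quad\text{in }B,\qquad f_k-f_{k+1}=2^{-k-1}\eps v .
\end{equation}
Define
\begin{gather*}
 \mu_k=\int_{S_k}v\dd x,\qquad E_k=\iint_{S_k\times S_k}g^p\dd\nu,\qquad
 X_k=\mu_k+E_k/H,\\
 Y_k=\iint_{S_k\times S_k}g^{p-2}\,v(x)v(y)\,|x-y|^2\dd\nu .
\end{gather*}
By hypothesis, $X_0\le C_0$ for a constant $C_0$. Put $\gamma=(1-s)/n$, and fix
$b$ with $b\ge2^{n+sp+1}$ and $b^{2\gamma/p}\ge16$. We show by induction that, if
$H$ is large enough, then
\begin{equation}\label{eq:induction}
 X_j\le C_0b^{-j}\qquad\text{for all }j\ge0 .
\end{equation}
This proves the lemma. Indeed, it implies that $v$ has integral zero over
$B_\rho\cap\{u<(m+\eps)v\}$, while $v>0$ on this set. So assume that
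\eqref{eq:induction} holds for $j\le k$.

\smallskip
\emph{Step 1: the energy inequality.}
Choose a smooth cutoff $0\le\eta\le1$, equal to one on $B_{\rho_{k+1}}$ and
supported in $\{|x|<(1+3\cdot2^{-k})\rho\}\subset B_{4\rho}$, with
$|\nabla\eta|\le C2^k$. Let $t$ be $t_k$ or $t_{k+1}$, and put $f=tv-u$. Then
$B_{\rho_j}\cap\{f>0\}\subset S_j$ for $j\le k$.

Let $x\in\supp\eta$ with $f(x)>0$, and let
$y\in B_{\rho_j}\setminus B_{\rho_{j+1}}$ with $j<k$. Then
$|x-y|\ge2^{-j-1}\rho$. Also, by \eqref{eq:levels},
$\kappa_t\Delta f\ge-Cf_+(y)\ge-C\eps\,v(y)\mathbf 1_{S_j}(y)$. Using
\eqref{eq:source} and \eqref{eq:induction}, we find for almost every such $x$
that
\[
 G_t(x,\rho_k)\ge H\eps-C\eps\sum_{j<k}2^{j(n+sp)}\mu_j
 \ge(H-C)\eps\ge\tfrac12H\eps,
\]
provided $H$ is large. Lemma~\ref{lem:caccioppoli} with $R=\rho_k$ and
\eqref{eq:levels} now give
\begin{equation}\label{eq:step1}
 \iint_{B_{\rho_k}\times B_{\rho_k}}g^{p-2}|\Delta(\eta f_+)|^2\dd\nu
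 +H\eps\int\eta^2f_+\dd x\le C4^k\eps^2Y_k
\end{equation}
for both $f=f_k$ and $f=f_{k+1}$.

\smallskip
\emph{Step 2: comparison of the two levels.}
On $S_{k+1}$ we have $\eta=1$, $f_{k+1}>0$, and $f_k\ge2^{-k-1}\eps v$. The
second term in \eqref{eq:step1}, with $f=f_k$, therefore gives
$H\mu_{k+1}\le C8^kY_k$. Next, by \eqref{eq:levels},
\[
 |\Delta v|\le2^{k+1}\eps^{-1}\bigl(|\Delta f_k|+|\Delta f_{k+1}|\bigr),\qquad
 |\Delta u|\le|\Delta f_k|+\Lambda|\Delta v| .
\]
As $\eps\le\Lambda$, it follows that
\[
 g^p\le C4^k\eps^{-2}g^{p-2}\bigl(|\Delta f_k|^2+|\Delta f_{k+1}|^2\bigr).
\]
On $S_{k+1}\times S_{k+1}$ we have $\Delta f=\Delta(\eta f_+)$ for both choices
of $f$. The first term in \eqref{eq:step1} thus gives $E_{k+1}\le C16^kY_k$.
Altogether,
\begin{equation}\label{eq:step2}
 HX_{k+1}\le C16^kY_k ,
\end{equation}
and $\eps$ has disappeared.

\smallskip
\emph{Step 3: the superlinear bound.}
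For $x,y\in B$ we have $(v(x)v(y))^{p/2}\le Cv(x)v(y)$ and
$|x-y|^{p(1-s)}\le C|x-y|^{1-s}$. By H\"older's inequality with exponents
$p/(p-2)$ and $p/2$, which is not needed if $p=2$,
\[
 Y_k\le CE_k^{1-2/p}\biggl(\int_{S_k}v(x)\int_{S_k}
 \frac{v(y)}{|x-y|^{n-(1-s)}}\dd y\dd x\biggr)^{2/p}.
\]
We may assume $\mu_k>0$. Split the inner integral at $|x-y|=\ell$, where
$\ell=\mu_k^{1/n}$. Since $v\le\Lambda$, it is at most
$C\ell^{1-s}+\ell^{1-s-n}\mu_k\le C\mu_k^\gamma$. Hence
\begin{equation}\label{eq:step3}
 Y_k\le CE_k^{1-2/p}\mu_k^{2(1+\gamma)/p}\le CH^{1-2/p}X_k^{1+2\gamma/p}.
\end{equation}

Combining \eqref{eq:step2} and \eqref{eq:step3} with $X_k\le C_0b^{-k}$ and the
choice of $b$, we obtain
\[
 X_{k+1}\le CH^{-2/p}\,16^k\,b^{-2k\gamma/p}X_k\le CH^{-2/p}X_k\le X_k/b,
\]
provided $H$ is large. Neither condition on $H$ depends on $k$, so the induction
is complete.
\end{proof}

\section{Boundary comparison}\label{sec:comparison}

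We now verify \eqref{eq:source} with the help of a corkscrew ball, and then
iterate over scales. In this section $\Om$ satisfies the $(L,r_0)$-corkscrew
condition.

\subsection{A weak Harnack inequality for differences}

\begin{prop}\label{prop:weak}
There is $\rho=\rho(n,s,p,L)\in(0,1/10]$ such that the following holds. Let
$z\in\partial\Om$, $0<r\le r_0$, and $u,v\in\cS(B_{4r}(z))$. If $m\ge0$ and
$u\ge mv$ in $B_r(z)$, then
\begin{equation}\label{eq:weak}
 \fint_{B^*_r(z)}(u-mv)\le CN(v,z,r)\inf_{D_{\rho r}(z)}\Bigl(\frac uv-m\Bigr)
 +CN\bigl((mv-u)_+,z,r\bigr).
\end{equation}
\end{prop}

\begin{proof}
Take $z=0$ and $r=1$, and abbreviate $N(f)=N(f,0,1)$ and $B^*=B_1^*(0)$. The
statement is unchanged if $(u,v,m)$ is replaced by $(au,bv,am/b)$ with $a,b>0$.
So we may assume that $N(u)=N(v)=1$. By Proposition~\ref{prop:basic},
\[
 u,v\le C\ \text{ in }B_1,\qquad [u]_{B_{1/2}},[v]_{B_{1/2}}\le C,\qquad
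 u,v\ge c_0\ \text{ in }B^*,
\]
with a constant $c_0>0$. In particular, $m\le C$. By part (c) of that proposition
we can fix $\rho\le1/10$ so that $u\le c_0/2$ in $B_{5\rho}$. Then $B^*$ is
disjoint from $B_{5\rho}$. Put
\[
 I=\fint_{B^*}(u-mv)\le C,\qquad T=N\bigl((mv-u)_+\bigr).
\]

Let $0<\eps\le1$ and $t\in[m+\eps,m+2\eps]$. Let $x\in B_{4\rho}$ satisfy
$u(x)<tv(x)$, and let $y\notin B_{5\rho}$. Then $|x-y|\ge\rho\max\{1,|y|\}$ and
\[
 \Delta(tv-u)\ge(u-tv)(y)\ge\bigl[(u-mv)_+-(mv-u)_+-2\eps v\bigr](y).
\]
By \eqref{eq:kappa}, $0\le\kappa_t\le C(1+u(y)+v(y))^{p-2}$. If $y\in B^*$, then
$|\Delta u|\ge c_0/2$, and so $\kappa_t\ge c$. Therefore
\begin{align*}
 G_t(x,5\rho)&\ge cI-C\int_{\R^n}
 \frac{(1+u+v)^{p-2}\bigl((mv-u)_++\eps v\bigr)}{\max\{1,|y|\}^{n+sp}}\dd y\\
 &\ge cI-CN(1+u+v)^{p-2}\,N\bigl((mv-u)_++\eps v\bigr)\\
 &\ge c_1I-C_1(T+\eps),
\end{align*}
where the second line is H\"older's inequality.

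Let $H$ be the constant of Lemma~\ref{lem:growth} for this $\rho$ and for a
constant $\Lambda$ that exceeds $m+2$ and the above bounds on $u$ and $v$. Since
$I\le C$, we may enlarge $H$ by a constant so that $H\ge c_1I$. If $c_1I\le C_1T$,
then \eqref{eq:weak} is trivial. Otherwise we choose
\[
 \eps=\frac{c_1I-C_1T}{C_1+H}\in(0,1].
\]
Then \eqref{eq:source} holds, and Lemma~\ref{lem:growth} gives $u/v-m\ge\eps$ in
$D_\rho(0)$. This is \eqref{eq:weak}.
\end{proof}

\subsection{Decay of the oscillation}

\begin{prop}\label{prop:osc}
Let $z,r,u,v,\rho$ be as in Proposition~\ref{prop:weak}. Assume that
$N(u,z,r)\asymp N(v,z,r)$, and put $q=u/v$. Then $q\asymp1$ in $D_{\rho r}(z)$,
and there is $\alpha_0=\alpha_0(n,s,p,L)\in(0,1)$ such that
\[
 \osc_{D_{\tau r}(z)}q\le C\tau^{\alpha_0}\qquad\text{for }0<\tau\le\rho .
\]
\end{prop}

\begin{proof}
Take $z=0$ and $r=1$. By Proposition~\ref{prop:basic}(c), the inequality
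\eqref{eq:weak} with $m=0$ gives $q\ge c$ in $D_\rho(0)$. Interchanging $u$ and
$v$ gives $q\le C$ there.

For $k\ge1$ put $r_k=\rho^k$ and $B_k^*=B^*_{r_k}(0)$. Let $m_k$ and $M_k$ be the
infimum and supremum of $q$ over $D_{r_k}(0)$, and set
\[
 \omega_k=M_k-m_k,\qquad d_k=\omega_k-\omega_{k+1}\ge0,\qquad
 e_k=(m_kv-u)_++(u-M_kv)_+ .
\]
Since $q\asymp1$ on $B_k^*$, Proposition~\ref{prop:basic}(c) shows that
$N(u,0,r_k)\asymp N(v,0,r_k)\asymp v$ on $B_k^*$. Apply \eqref{eq:weak} at radius
$r_k$ to the triples $(u,v,m_k)$ and $(v,u,1/M_k)$. As $M_k\asymp M_{k+1}\asymp1$,
the results are
\begin{align*}
 \fint_{B_k^*}(u-m_kv)&\le CN(v,0,r_k)(m_{k+1}-m_k)+CN(e_k,0,r_k),\\
 \fint_{B_k^*}(M_kv-u)&\le CN(v,0,r_k)(M_k-M_{k+1})+CN(e_k,0,r_k).
\end{align*}
Add them and divide by $N(v,0,r_k)$. This gives
\begin{equation}\label{eq:osc}
 \omega_k\le Cd_k+C\frac{\|e_k\|_k}{\|v\|_k},\qquad\text{where }
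 \|f\|_k^{p-1}=\int_{\R^n}\frac{|f(y)|^{p-1}}{\max\{r_k,|y|\}^{n+sp}}\dd y .
\end{equation}

We next estimate the last term. For $k\ge2$,
\[
 \|v\|_k^{p-1}-\|v\|_{k-1}^{p-1}
 \ge\tfrac12r_k^{-n-sp}\int_{B_k^*}v^{p-1}\ge c\,\|v\|_k^{p-1}.
\]
Hence there is a constant $\lambda\in[1/2,1)$ such that
\begin{equation}\label{eq:decay}
 \|v\|_j\le\lambda^{k-j}\|v\|_k\qquad\text{for }1\le j\le k .
\end{equation}
In $B_{r_i}$, for $1\le i\le k$, we have
$e_k\le(\omega_i-\omega_k)v=(d_i+\dots+d_{k-1})v$. Therefore, almost everywhere in
$\R^n$,
\[
 e_k\le\sum_{j=1}^{k-1}d_j\,v\,\mathbf 1_{\{|y|\ge r_{j+1}\}}
 +C(u+v)\mathbf 1_{\{|y|\ge r_1\}} .
\]
Now $\|f\mathbf 1_{\{|y|\ge r_j\}}\|_k\le\|f\|_j$ for $j\le k$, and
$\|u\|_1\le C\|v\|_1$. The triangle inequality, \eqref{eq:decay}, and
\eqref{eq:osc} thus give
\[
 \omega_k\le C\Sigma_k,\qquad\text{where }
 \Sigma_k=\lambda^k+\sum_{j=1}^k\lambda^{k-j}d_j .
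\]

We finish by hole filling. Put $F_k=\omega_{k+1}+\Sigma_k$, so that
$F_k\le C\Sigma_k$. Since $\Sigma_{k+1}=\lambda\Sigma_k+d_{k+1}$,
\[
 F_{k+1}=\omega_{k+1}+\lambda\Sigma_k=F_k-(1-\lambda)\Sigma_k\le(1-c)F_k .
\]
As $F_1=\omega_1+\lambda\le C$, we conclude that $\omega_k\le C(1-c)^k$, which
proves the oscillation estimate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $w=0$, $r=1$, and $N(u,0,1)=N(v,0,1)=1$. Put $q=u/v$. Let
$x\in D_1(0)$, put $d=\dist(x,\partial\Om)<1$, and choose $z\in\partial\Om$ with
$|x-z|=d$. Then $B_2(z)\subset B_4$. By \eqref{eq:N},
Proposition~\ref{prop:osc} applies at $z$ with radius $1/2$ and gives
\begin{equation}\label{eq:boundary}
 q\asymp1\ \text{ in }D_{\rho/2}(z),\qquad
 \osc_{D_\ell(z)}\log q\le C\ell^{\alpha_0}\ \text{ for }0<\ell\le\rho/2 .
\end{equation}
Also $B_d(x)\subset D_4(0)$. Proposition~\ref{prop:basic}(b), with radius $d/4$,
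gives
\begin{equation}\label{eq:interior}
 u(x)\asymp N(u,x,d/4),\qquad
 |\log u(x)-\log u(y)|\le C\Bigl(\frac{|x-y|}{d}\Bigr)^\beta
\end{equation}
for $y\in B_{d/4}(x)$, and the same holds for $v$.

If $d<\rho/2$, then $q(x)\asymp1$ by \eqref{eq:boundary}. If $d\ge\rho/2$, then
$u(x)\asymp1\asymp v(x)$ by \eqref{eq:interior} and \eqref{eq:N}. Thus $q\asymp1$
in $D_1(0)$, which proves \eqref{eq:bhi}.

Let now $y\in D_1(0)$ and $h=|x-y|>0$. If $\sqrt h\ge\rho/4$, then
\eqref{eq:holder} follows from $q\asymp1$. Assume that $\sqrt h<\rho/4$. If
$d\le\sqrt h$, then $x,y\in D_{2\sqrt h}(z)$, and \eqref{eq:boundary} gives
$|\log q(x)-\log q(y)|\le Ch^{\alpha_0/2}$. If $d>\sqrt h$, then
$h/d<\sqrt h<1/4$, and \eqref{eq:interior} gives the bound $Ch^{\beta/2}$. This
proves \eqref{eq:holder} with $\alpha=\frac12\min\{\alpha_0,\beta\}$.\qed

\section{Concluding remarks and further research}\label{sec:concluding}

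\subsection{The geometric assumptions}

No Harnack chains occur in the proof, because \eqref{eq:N} compares distant balls
directly. In particular, $\Om$ need not be connected. The exterior corkscrews
enter only through the decay in Proposition~\ref{prop:basic}(c), which provides
the bound $\kappa_t\ge c$ in the proof of Proposition~\ref{prop:weak}. We do not
know whether \eqref{eq:holder} holds for $p>2$ without any exterior condition.

\subsection{More general operators}

We have used only the symmetry of the kernel and its two-sided comparability with
$|x-y|^{-n-sp}$. Theorem~\ref{thm:DKP} is proved in the cited papers for all
measurable kernels with these properties. Theorem~\ref{thm:main} therefore holds
for them with the same proof, with constants that also depend on the ellipticity
bounds.

The condition $p\ge2$ is needed for the upper bounds on $\kappa_t$ and in Step~3
of Lemma~\ref{lem:growth}, and we make no claim for $1<p<2$. The gain
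$\gamma=(1-s)/n$ and the source term \eqref{eq:source} are both non-local
effects. Accordingly, the argument gives no information about the limit $s\to1$.

\end{document}
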